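\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Smallest gaps of the two-dimensional Coulomb gas\\ away from the determinantal temperature}
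\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the closest pairs of particles in the planar Coulomb gas at inverse temperature $\beta$, for any confining potential that is $C^2$ near its coincidence set. We show that there is an absolute constant $\beta_*>2$ such that, for $0<\beta<\beta_*$, the gaps magnified by $n^{\frac12+\frac1{\beta+2}}$ and their locations converge to a Poisson process of intensity $\kappa_\beta|u|^\beta\rho(z)^{2+\beta/2}$, where $\rho$ is the equilibrium density. For arbitrary $\beta>0$, every subsequential limit is a Cox process of the same form, with $\kappa_\beta$ replaced by a random function lying between two positive constants. This determines the limiting laws of the ratios and directions of the smallest gaps at all temperatures. These results extend a theorem of Charlier for $\beta=2$ and real analytic potentials. To pass beyond $\beta=2$, we prove a dimension-free $\db$-estimate for a weight that is not plurisubharmonic.
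\end{abstract}

\section{Introduction}

Let $\beta>0$. The planar Coulomb gas with $n$ particles and potential $Q$ is the probability measure
\begin{equation}\label{gas}
\frac{1}{Z_{n,\beta,Q}}\prod_{1\le j<k\le n}|z_j-z_k|^{\beta}\prod_{j=1}^n e^{-\frac{\beta}{2}nQ(z_j)}d^2z_j,\qquad z_1,\dots,z_n\in\C .
\end{equation}
For large $n$ the particles fill a compact set, the droplet, and a typical particle is at distance about $n^{-1/2}$ from its neighbours. We are interested in the few pairs that are much closer than this.

\medskip For log-gases in one dimension, Poisson limits for the smallest gaps were obtained by Ben Arous and Bourgade \cite{BB} for the CUE and GUE, and by Feng and Wei \cite{FW} for the circular ensemble with integer $\beta$. For \eqref{gas}, the limit theorems we know of all concern the determinantal case $\beta=2$. Shi and Jiang \cite{SJ} treated $Q(z)=|z|^2$. Charlier \cite{C} treated regular potentials that are real analytic and strictly subharmonic near a droplet bounded by a smooth Jordan curve. For general $\beta$, after the separation estimates of \cite{A18,AR}, Thoma \cite{T} proved that the $k$-th smallest gap has order $n^{-\frac12-\frac1{\beta+2}}$. He gave polynomial tail bounds, but no limit law.

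\medskip Two recent papers on the range $\beta\le2$ are also close to ours. Boursier and Lebl\'e \cite{BL} proved that for $\beta\le2$ correlations decay exponentially and the Gibbs state is unique among processes with controlled fluctuations. Chafa\"i \cite{Ch} derived an optimal Poincar\'e inequality at $\beta=2$ from a $\db$-estimate. We do not use their results, but we use the idea of \cite{Ch} in Appendix \ref{app}.

\medskip Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous and finite on some disc, with $Q(z)\ge(2+\epsilon)\log|z|$ for some $\epsilon>0$ and all large $|z|$. Let $\mu$ be the probability measure minimizing $-\iint\log|z-w|\,d\mu\, d\mu+\int Q\,d\mu$, and let $\cS$ be its support. Put
\[
\widehat Q(z)=\ell_Q+2\int\log|z-w|\,d\mu(w),
\]
where the constant $\ell_Q$ is such that $Q=\widehat Q$ quasi-everywhere on $\cS$. The coincidence set $\cS^*=\{Q\le\widehat Q\}$ is compact and contains $\cS$. We call $Q$ \emph{admissible} if it is $C^2$ in a neighbourhood of $\cS^*$. In that case (see \cite{ST,HM}) we have $Q\ge\widehat Q$ everywhere, and
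\[
d\mu=\rho\,d^2z,\qquad \rho=\frac{\Delta Q}{4\pi}\mathbf 1_{\cS}.
\]
Nothing is assumed about the shape of $\cS$. The density $\rho$ may vanish on part of $\cS$, and $\cS^*$ may be larger than $\cS$.

\medskip Set $L_n=n^{\frac12+\frac1{\beta+2}}$ and $\HH_+=\{u:\im u\ge0\}$. We record the gaps and their locations in the point process
\begin{equation}\label{chi}
\chi^{(n)}=\sum_{i,j:\ \im z_i>\im z_j}\delta_{(L_n(z_i-z_j),\,z_j)}\qquad\text{on }\HH_+\times\C .
\end{equation}
In \cite{C}, only the nearest such $z_i$ is kept for each $j$. By \eqref{triple} below, the two versions agree on any bounded range of gaps with probability tending to one.

\begin{theorem}\label{thm1}
There is an absolute constant $\beta_*>2$ with the following property. For every $\beta\in(0,\beta_*)$ there is $\kappa_\beta\in(0,\infty)$ such that, for every admissible $Q$, the process $\chi^{(n)}$ converges in distribution to the Poisson process on $\HH_+\times\C$ with intensity
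\[
\kappa_\beta\,|u|^{\beta}\rho(z)^{2+\beta/2}\,d^2u\,d^2z .
\]
\end{theorem}

The constant measures the cost of fusing two charges. We show that
\begin{equation}\label{kappa}
\kappa_\beta=\pi^{1+\beta/2}\lim_{m\to\infty}\frac{mZ_m^*}{Z_m},
\end{equation}
where, with $V(x)=\prod_{i<j}(x_i-x_j)$,
\[
Z_m=\int_{\C^m}|V(x)|^\beta e^{-\frac\beta2\sum|x_k|^2}dx,\qquad
Z_m^*=\int_{\C}\int_{\C^{m-2}}|V(x)|^\beta e^{-\beta|y|^2}\prod_{k=1}^{m-2}|y-x_k|^{2\beta}e^{-\frac\beta2|x_k|^2}dx\,d^2y .
\]
A ratio of the same kind appears on the circle in \cite{FW}. Comparison with \cite{C} gives $\kappa_2=\pi$.

\begin{remark}
For $\beta=2$, Theorem \ref{thm1} removes the hypotheses that \cite[Remark 1.2]{C} expected to be unnecessary. It also removes real analyticity and strict subharmonicity. In particular it covers the induced Ginibre and truncated unitary ensembles, for which \cite{C} gives numerical evidence.
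\end{remark}

At an arbitrary temperature, Theorem \ref{thm1} holds up to a bounded random factor in the intensity.

\begin{theorem}\label{thm2}
For every $\beta>0$ there are constants $0<\kappa_\beta^-\le\kappa_\beta^+<\infty$ with the following property. If $Q$ is admissible, every subsequence of $\chi^{(n)}$ has a further subsequence that converges in distribution to a Cox process with random intensity
\[
\kappa(z)\,|u|^{\beta}\rho(z)^{2+\beta/2}\,d^2u\,d^2z,\qquad \kappa_\beta^-\le\kappa(z)\le\kappa_\beta^+ .
\]
\end{theorem}

Write the first coordinates of the atoms of $\chi^{(n)}$ as $t_k^{(n)}e^{i\theta_k^{(n)}}$, with $t_1^{(n)}<t_2^{(n)}<\cdots$.

\begin{corollary}\label{cor}
Let $Q$ be admissible.
\begin{enumerate}
\item[(i)] Let $\beta<\beta_*$ and $\mathcal J=\pi\kappa_\beta\int\rho^{2+\beta/2}d^2z$. Then $t_k^{(n)}$ converges in distribution to the law with density
\begin{equation}\label{density}
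\frac{\mathcal J^k}{(k-1)!\,(\beta+2)^{k-1}}\,x^{k(\beta+2)-1}e^{-\frac{\mathcal J}{\beta+2}x^{\beta+2}},\qquad x>0 .
\end{equation}
\item[(ii)] For every $\beta>0$, the variables $\big(t_k^{(n)}/t_{k+1}^{(n)}\big)^{k(\beta+2)}$ and $\theta_k^{(n)}/\pi$, $k\ge1$, converge jointly to independent uniform variables on $[0,1]$.
\item[(iii)] For every $\beta>0$ there are $c,C>0$ such that, for all $x>0$,
\[
e^{-Cx^{\beta+2}}\le\liminf_{n\to\infty}\PP(t_1^{(n)}>x)\le\limsup_{n\to\infty}\PP(t_1^{(n)}>x)\le e^{-cx^{\beta+2}} .
\]
\end{enumerate}
\end{corollary}

The upper bound in (iii) improves the bound $Cx^{-(4+2\beta)/(4+\beta)}$ of \cite{T}.

\begin{remark}
We do not prove Theorem \ref{thm1} for all $\beta$, and the value of $\beta_*-2$ given by our argument is small. The restriction enters only through the concentration estimate in Theorem \ref{conc}, so Theorem \ref{thm1} holds at every $\beta$ where that estimate does. Heuristically, the estimate should fail at a first-order freezing transition, if there is one. A partial result for $\beta=6$ is given in Remark \ref{six}.
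\end{remark}

\paragraph{Outline.} No correlation kernel is available, so our method differs from that of \cite{SJ,C}. Section \ref{sec2} collects estimates on the conditional law of one particle and on charge fluctuations, and states the concentration theorem for the quadratic potential. In Section \ref{sec3} we first show that $\chi^{(n)}$ is close to a Cox process directed by the pairs at a small microscopic distance. We then count these pairs by comparing the gas in a large microscopic disc with the quadratic model. The concentration theorem is proved in Appendix \ref{app}.

\section{Estimates on the gas}\label{sec2}

We write $D(x,R)$ for an open disc, $\zeta=Q-\widehat Q$ and $\gamma=\min(1,\beta)$. Throughout, $n$ is large. The following confinement property is known (see \cite{A21}); we include its short proof.

\begin{lemma}\label{confine}
If $\mathcal N$ is an open neighbourhood of $\cS^*$, then $\PP(z_1,\dots,z_n\in\mathcal N)\to1$.
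\end{lemma}

\begin{proof}
Given the other particles, $z_1$ has density $p=|P|^\beta e^{-\beta nQ/2}$, where $P$ is a polynomial of degree $n-1$. Near $\cS$ we have $\Delta\log p\ge-Cn$. The mean value inequality on discs of radius $n^{-1/2}$ and Jensen's inequality therefore give $p\le Cn$ on $\cS$. The function $\beta\log|P|-\beta n\widehat Q/2$ equals $\log p$ on $\cS$, is subharmonic off $\cS$, and tends to $-\infty$ at infinity. By the maximum principle, $p\le Cne^{-\beta n\zeta/2}$ on $\C$. Since $\zeta\ge c\log(2+|z|)$ outside $\mathcal N$, a union bound finishes the proof.
\end{proof}

Let $\phi$ be a smooth cutoff, equal to $1$ near $\cS^*$ and supported where $Q$ is $C^2$. For large $C$, the potential $\phi Q+(1-\phi)(|z|^2+C)$ has the same $\mu$ and $\cS^*$ as $Q$. By Lemma \ref{confine}, the total variation distance between the two gases tends to zero. \emph{We therefore assume from now on that $Q\in C^2(\C)$ has bounded Hessian.} We use the microscopic coordinates $x_j=\sqrt n\,z_j$.

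\subsection{The conditional density of one particle}

Define
\[
g(x)=\int_{|x|}^\infty\Big(1+\frac1t\Big)e^{-t}dt,\qquad s(x)=\log|x|+g(x).
\]
Then $g(x)\ge e^{-|x|}$. By Newton's theorem, $s=\mathsf k*\log|\cdot|$, where $\mathsf k(x)=e^{-|x|}/(2\pi)$ is a probability density. In particular $s\in C^2$, $\nabla s$ is bounded, and $\Delta s=e^{-|x|}$.

In this subsection, $(x_1,\dots,x_n)$ has any probability density proportional to
\begin{equation}\label{general}
|V(x)|^\beta e^{-U(x)},\qquad U\in C^2\text{ symmetric},\quad|\nabla_1^2U|\le A_0 .
\end{equation}
This includes our gas. Let $\E_1$ be the conditional expectation given $x_2,\dots,x_n$, and let $p$ be the conditional density of $x_1$. For $j\ge2$ set
\[
q_j(u)=\frac{p(x_j+u)}{|u|^\beta},\qquad\sigma_j(L)=\int_{|u|<L}q_j(u)\,d^2u,\qquad\lambda=\sum_{j\ge2}q_j(0),
\]
where $q_j(0)$ is defined by continuity. Put $\Gamma_i=\sum_{j\ne i}g(x_i-x_j)$. Part (a) of the next lemma is a form of the isotropic averaging method of \cite{T}.

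\begin{lemma}\label{cond}
The following hold with constants depending only on $\beta$ and $A_0$, and on $L$ where indicated.
\begin{enumerate}
\item[(a)] $\E_1e^{\beta\Gamma_1}\le C$ and $\sum_j\sigma_j(L)\le C_L$.
\item[(b)] For $|u|,|v|\le1$ we have $q_j(u)\le C\sigma_j(3)$ and $|q_j(u)-q_j(v)|\le C|u-v|^\gamma\sigma_j(3)$. In particular $\lambda\le C$.
\item[(c)] If $n\ge4$ and $\E|x_1|^2\le A_0n$, then $\E\lambda\ge c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Jensen's inequality and the bound on $\nabla_1^2U$,
\[
\log(\mathsf k*p)\ge\mathsf k*\log p\ge\log p+\beta\sum_{j\ge2}g(\cdot-x_j)-C .
\]
Exponentiating and integrating gives the first claim. The second follows because $|x|^{-\beta}\mathbf 1_{|x|<L}\le C_L(e^{\beta g(x)}-1)$ and $\sum_j(e^{\beta g(x_1-x_j)}-1)\le e^{\beta\Gamma_1}$.

(b) Expand $U$ to first order in $x_1$ at $x_j$. This gives $q_j=|H|^\beta e^{-U_0}$, where $H$ is entire with zeros $x_k-x_j$, $k\ne1,j$, and where $|U_0(u)|\le C|u|^2$ and $|\nabla U_0(u)|\le C|u|$. Since $|H|^\beta$ is subharmonic, $\sup_{|u|\le2}|H|^\beta\le C\sigma_j(3)$. Both claims now follow from Cauchy's estimate for $H'$.

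(c) Call an index $j$ good if $|x_j|\le L\sqrt n$ and $\Gamma_j\le L$. For large fixed $L$, the expected number of good indices is at least $3n/4$. Partition $D(0,L\sqrt n)$ into at most $n/4$ sets of diameter at most $\ell=12L$. At most $n/4$ good particles have no other good particle in their set. By symmetry, with probability at least $1/2$ we have $|x_1-x_j|\le\ell$ for some $j$ in
\[
\mathcal G=\Big\{j\ge2:\sum_{k\ne1,j}g(x_j-x_k)\le L\Big\}.
\]
The set $\mathcal G$ does not depend on $x_1$. For $j\in\mathcal G$, the function $H$ has $O(1)$ zeros in $D(0,3\ell)$, all at distance at least $c$ from $0$. Divide $H$ by their Blaschke product to obtain $H_0$, and let $H_*=\sup_{D(0,3\ell)}|H|$. Harnack's inequality for $\log(H_*/|H_0|)\ge0$ gives, for $|u|\le\ell$,
\[
|H(u)|^2\le|H_0(u)|^2\le H_*|H_0(0)|\le CH_*|H(0)| .
\]
Hence $q_j(u)^2\le Cq_j(0)\sigma_j(4\ell)$. By Cauchy--Schwarz and (a),
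\[
\frac12\le\E\sum_{j\in\mathcal G}\int_{|u|\le\ell}|u|^\beta q_j(u)\,d^2u\le C\,\E\sqrt\lambda\le C\sqrt{\E\lambda}.\qedhere
\]
\end{proof}

Fix a smooth radial function $\psi\ge0$, supported in $D(0,1)$, with $\int\psi(u)|u|^\beta d^2u=1$. Put $\psi_r=r^{-\beta-2}\psi(\cdot/r)$, and for a finite configuration put $S_r=\sum_{i\ne j}\psi_r(x_i-x_j)$. Lemma \ref{cond} gives
\begin{equation}\label{meanS}
\tfrac1n\E S_r=\E\lambda+O(r^\gamma),\qquad0<r\le1 .
\end{equation}

\subsection{Multipole moments of a disc}

We return to the gas \eqref{gas}. Let $d\mu_n=\rho(x/\sqrt n)\,d^2x$ and $\nu=\sum_j\delta_{x_j}-\mu_n$. For $z\in\C$ and $R\ge1$, write $D=D(\sqrt nz,R)$ and
\[
\mathsf a_k=\int_{D}\Big(\frac{x-\sqrt nz}{R}\Big)^kd\nu(x),\qquad
\mathsf b_k=\int_{\C\setminus D}\Big(\frac{R}{x-\sqrt nz}\Big)^kd\nu(x),
\]
\[
\mathcal A(z,R)=\frac1{R^2}\sum_{k\ge0}\frac{|\mathsf a_k|^2}{k+1},\qquad
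\mathcal B(z,R)=\frac1{R^2}\sum_{k\ge1}\frac{|\mathsf b_k|^2}{k}.
\]

\begin{lemma}\label{multi}
Uniformly in $n$,
\[
\int_1^\infty\E\int_\C\mathcal A(z,R)\,d^2z\,\frac{dR}R\le C,\qquad\sup_{R\ge1}\E\int_\C\mathcal B(z,R)\,d^2z\le C .
\]
\end{lemma}

\begin{proof}
We first recall the usual energy bound (compare \cite{SS}), with a proof that uses only the boundedness of $\rho$. Let $\mathcal E=-\iint_{x\ne y}\log|x-y|\,d\nu\,d\nu$. The density of $(x_j)$ is
\[
Z^{-1}\exp\Big(-\frac\beta2\mathcal E-\frac\beta2n\sum_j\zeta(z_j)\Big).
\]
Cut a square of side $C\sqrt n$ containing $\sqrt n\,\cS$ into $O(\sqrt n)$ vertical strips, each of integer $\mu_n$-mass $O(\sqrt n)$. Cut each strip into rectangles of mass one. The diameters of these $n$ rectangles add up to $O(n)$. Let $\mu^1,\dots,\mu^n$ be the restrictions of $\mu_n$ to them. Under $\mu^1\otimes\dots\otimes\mu^n$, the mean of $\mathcal E$ is $\sum_i\iint\log|x-y|\,d\mu^id\mu^i\le Cn$. Jensen's inequality gives $Z\ge n!\,C^{-n}$. Hence $\E e^{\beta\mathcal E/2}\le(Cn)^n/Z\le C^n$, and $\E\,\mathcal E\le Cn$.

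Now use $-\log=g-s$. Since $g\ge0$ is integrable and $\widehat{\mathsf k}(\xi)=(1+|\xi|^2)^{-3/2}$, we get
\[
\mathcal E\ge\frac1{2\pi}\int\frac{|\widehat\nu(\xi)|^2}{|\xi|^2(1+|\xi|^2)^{3/2}}\,d^2\xi-Cn .
\]
For high frequencies, note that the Bessel kernel with Fourier transform $(4+|\xi|^2)^{-7/6}$ is positive and $O(e^{-|x|})$. Lemma \ref{cond}(a) thus gives $\E\int|\widehat\nu|^2(4+|\xi|^2)^{-7/6}d^2\xi\le Cn$. Together, these bounds give
\begin{equation}\label{spec}
\frac1n\,\E\int\frac{|\widehat\nu(\xi)|^2}{|\xi|^2(1+|\xi|)^{1/3}}\,d^2\xi\le C .
\end{equation}

The Fourier transforms of $(x/R)^k\mathbf 1_{|x|<R}$ and $(R/x)^k\mathbf 1_{|x|\ge R}$ have moduli $2\pi R|J_{k+1}(R|\xi|)|/|\xi|$ and $2\pi R|J_{k-1}(R|\xi|)|/|\xi|$, where $J_k$ is the Bessel function. By Plancherel's formula,
\[
\int\mathcal A\,d^2z=\frac1n\int\frac{|\widehat\nu|^2}{|\xi|^2}\sum_{k\ge1}\frac{J_k(R|\xi|)^2}k\,d^2\xi,\qquad
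\int\mathcal B\,d^2z=\frac1n\int\frac{|\widehat\nu|^2}{|\xi|^2}\sum_{k\ge1}\frac{J_{k-1}(R|\xi|)^2}k\,d^2\xi .
\]
We use $\sum_{k\in\mathbb Z}J_k^2=1$, $J_0(t)=1+O(t^2)$, and Landau's bound $|J_k(t)|\le t^{-1/3}$ \cite{L}. With Cauchy--Schwarz, they bound the two sums by $C\min(t^2,t^{-1/3})$ and $C\min(1,t^{-1/3})$ respectively, where $t=R|\xi|$. The integral of the first against $dR/R$ on $[1,\infty)$ is $O((1+|\xi|)^{-1/3})$, and so is the second for each $R\ge1$. Now apply \eqref{spec}.
\end{proof}

\subsection{Concentration for the quadratic potential}

For $b>0$, let $\G_m^b$ be the probability measure on $\C^m$ with density proportional to $|V(x)|^\beta e^{-\frac\beta2b\sum|x_i|^2}$. We use the same symbol for its expectation. Let $\vartheta_{ij}=(1+|x_i-x_j|^2)^{-2}$. A smooth bounded symmetric function $F:\C^m\to\R$ is called \emph{$A$-tame} if it is invariant under simultaneous rotation of all the $x_i$ about $0$, and if for all $i,j$
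\[
|\nabla_iF|\le A,\qquad|\nabla_i\nabla_jF|\le A\vartheta_{ij},\qquad\sum_k|\nabla_i\nabla_kF|\le A .
\]

\begin{theorem}[Concentration]\label{conc}
There is an absolute constant $\beta_*>2$ with the following property. For $0<\beta<\beta_*$ and $b,A,\eta>0$ there is $c>0$ such that, for all $m$ and all $A$-tame $F$,
\[
\G_m^b\big(|F-\G_m^bF|>\eta m\big)\le2e^{-cm}.
\]
\end{theorem}

The proof is in Appendix \ref{app}. For $\beta\le2$ it follows quickly from H\"ormander's estimate, and in view of \cite{BL,Ch} we claim no novelty for that case.

We apply the theorem to a truncation of $S_r$. Fix a smooth function $\Xi:\R\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $M\ge1$ set
\begin{equation}\label{F}
F=\sum_lF_l,\qquad F_l=\Xi(N_l/M)\sum_{j\ne l}\psi_r(x_l-x_j),\qquad N_l=\sum_j\vartheta_{lj}.
\end{equation}
With constants depending on $r$ and $M$, we have $|F_l|\le C$, $|\nabla_iF_l|\le C\vartheta_{il}$, and
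\[
|\nabla_i\nabla_jF_l|\le C\vartheta_{il}(\vartheta_{jl}+\mathbf 1_{i=j}).
\]
Also, deleting $x_i$ changes $F_l$ by at most $C\vartheta_{il}$. All these quantities vanish unless $N_l\le2M+1$, and a unit square contains $O(M)$ such particles $x_l$. Summing over $l$, we find $A=A(r,M)$ such that \emph{$F$ is $A$-tame, and deleting a particle changes $F$ by at most $A$.}

The truncation error satisfies $0\le S_r-F\le C_rM^{-1}\sum_lN_l^2$. If $n_\square$ denotes the number of particles in a unit lattice square $\square$, the inequalities of H\"older and Young give $\sum_lN_l^2\le C\sum_\square n_\square^3\le C\sum_l(1+\Gamma_l)^2$. So, under any law \eqref{general},
\begin{equation}\label{trunc}
\E N_1^2\le C,\qquad0\le\tfrac1n\E(S_r-F)\le C_r/M .
\end{equation}

\section{Proofs of main results}\label{sec3}

The pairs at microscopic distance less than $r$ define the random measure
\[
Y_r=\frac1n\sum_{i\ne j}\psi_r(x_i-x_j)\,\delta_{z_j}.
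\]
Our first lemma shows that this measure directs the much rarer pairs seen by $\chi^{(n)}$. Put $\varepsilon=n^{-1/(\beta+2)}$.

\begin{lemma}\label{cox}
Let $\beta>0$. Let $f:\HH_+\times\C\to[0,1]$ be Borel, with $f(u,z)=0$ for $|u|>\tau$, and put $\bar f(z)=\int_{\HH_+}f(u,z)|u|^\beta d^2u$. For $0<r\le1$,
\[
\Big|\E\prod_{y\in\chi^{(n)}}(1-f(y))-\E e^{-Y_r(\bar f)}\Big|\le C_\tau\big(r^\gamma+\varepsilon^\gamma+r^{-2\beta-4}n^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Extend $f$ by zero and put $f_{ij}=f((x_i-x_j)/\varepsilon,z_j)$. Since $n\varepsilon^{\beta+2}=1$, Lemma \ref{cond} gives
\begin{align}
n\,\E_1\sum_jf_{1j}&=\sum_j\int f(u,z_j)|u|^\beta q_j(\varepsilon u)\,d^2u=\sum_j\bar f(z_j)q_j(0)+O(\varepsilon^\gamma),\label{p1}\\
\E_1\sum_j\psi_r(x_1-x_j)\bar f(z_j)&=\sum_j\bar f(z_j)q_j(0)+O(r^\gamma),\label{p2}
\end{align}
with deterministic error bounds.

Let $N$ and $N'$ be the numbers of other particles within distance $1$ and $\tau\varepsilon$ of $x_1$. All moments of $N$ are bounded by Lemma \ref{cond}(a), and $\E N'\le C/n$ as in \eqref{p1}. If $x_j$ and $x_k$ are both within $\tau\varepsilon$ of $x_1$, then $|x_j-x_k|\le2\tau\varepsilon$. As $q_j(x_k-x_j)=0$, Lemma \ref{cond}(b) then gives $q_j\le C\varepsilon^\gamma\sigma_j(3)$ on $D(0,\tau\varepsilon)$. Hence
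\begin{equation}\label{triple}
n\,\E[N'\mathbf 1_{N'\ge2}]\le C\varepsilon^\gamma .
\end{equation}

For $t\in[0,1]$ let $G_t=e^{-(1-t)Y_r(\bar f)}\prod_{i\ne j}(1-tf_{ij})$. By symmetry,
\[
\frac d{dt}\E G_t=-n\,\E\sum_jf_{1j}G_t^{j}+\E\sum_j\psi_r(x_1-x_j)\bar f(z_j)G_t,
\]
where $G_t^j$ is $G_t$ without the factor $1-tf_{1j}$. Let $G_t'\in[0,1]$ be obtained from $G_t$ by deleting all pairs that contain the index $1$. This deletion changes $Y_r(\bar f)$ by at most $Cr^{-\beta-2}N/n$. Replacing $G_t^j$ and $G_t$ by $G_t'$ therefore costs at most
\[
n\,\E[N'\mathbf 1_{N'\ge2}]+Cr^{-2\beta-4}\,\E\big[N^2(\mathbf 1_{N'\ge1}+n^{-1})\big]\le C\varepsilon^\gamma+Cr^{-2\beta-4}n^{-1/2}.
\]
Since $G_t'$ does not depend on $x_1$, \eqref{p1} and \eqref{p2} show that the two resulting terms cancel up to $O(r^\gamma+\varepsilon^\gamma)$. Integrate over $t$.
\end{proof}

To analyse $Y_r$, we look at the gas in large microscopic discs. Fix a closed disc $\mathcal K$ containing $\cS^*$ in its interior. For $z\in\mathcal K$ and $R\ge1$, write
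\[
b=\pi\rho(z),\qquad X=\{x_j-\sqrt nz\}_{j=1}^n\cap D(0,R).
\]
On triples (configuration, $z$, $R$) consider the finite measure
\[
\mathbb M_{n,T}=\PP\otimes\mathbf 1_{\mathcal K}\,d^2z\otimes\mathbf 1_{[T,T^2]}\frac{dR}{R\log T}.
\]
We call a family of sets \emph{negligible} if its $\mathbb M_{n,T}$-measure satisfies $\lim_{T\to\infty}\limsup_{n\to\infty}=0$. The next lemma uses rotation averaging and Newton's theorem, in the spirit of \cite{LN}.

\begin{lemma}\label{transfer}
Let $\beta>0$.
\begin{enumerate}
\item[(a)] The set $\{|\#X-bR^2|>R\}$ is negligible.
\item[(b)] Let $E_m^b\subset\C^m$ be symmetric Borel sets, depending measurably on $b$. Suppose that for each $b>0$ we have $\limsup_m\frac1m\log\G_m^b(E_m^b)<0$. Then $\{b>0,\ X\in E^b_{\#X}\}$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $z$ is a Lebesgue point of $\rho$. We move $\sqrt nz$ to the origin. Below, $o(1)$ denotes a deterministic bound that tends to zero as $n\to\infty$, for fixed $z$ and $R$.

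(a) By Lemma \ref{multi}, $\{\mathcal A>\delta\}$ is negligible for each $\delta>0$. Since $\#X=\mathsf a_0+bR^2+o(1)$ and $|\mathsf a_0|\le R\mathcal A^{1/2}$, the claim follows.

(b) Discarding a set of $z$ of arbitrarily small area, we may assume that $b\ge c_0$ and that the $\limsup$ is less than $-c_0$, for a fixed $c_0>0$. On $D(0,2R)$, Taylor's formula gives
\[
\tfrac\beta2nQ(z+x/\sqrt n)=\tfrac\beta2b|x|^2+h_0(x)+o(1),
\]
where $h_0$ is a harmonic polynomial. Let $X^c$ be the set of particles outside $D(0,R)$, and put
\[
h(x)=h_0(x)-\beta\sum_{y\in X^c}\log|x-y|,\qquad\mathcal I(X,X^c)=\sum_{x\in X}\big(h(0)-h(x)\big).
\]

\underline{Step 1: $\mathcal I$ is small.} The function $n\zeta(z+x/\sqrt n)$ is nonnegative and vanishes at $0$. Its Laplacian $(\Delta Q-4\pi\rho)(z+x/\sqrt n)$ tends to zero in $L^2_{\rm loc}$. On each disc it is thus harmonic up to a uniform error $o(1)$, so by Harnack's inequality it is $o(1)$ locally uniformly. Moreover, on $D(0,R)$,
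\[
\int_{|y|<R}\log|x-y|\,d\mu_n(y)=\tfrac b2|x|^2+\text{const}+o(1).
\]
Writing $Q=\widehat Q+\zeta$, we deduce that for $|x|<R$
\[
h(0)-h(x)=\beta\int_{|y|\ge R}\log\Big|1-\frac xy\Big|\,d\nu(y)+o(1)=-\beta\re\sum_{k\ge1}\frac{\mathsf b_k}k\Big(\frac xR\Big)^k+o(1).
\]
For $k\ge1$, the function $x^k$ has mean zero on $D(0,R)$. Cauchy--Schwarz then gives $\int_{|x|<R}(x/R)^kd\mu_n=o(1)k^{-1/2}$. Summing over $x\in X$, we obtain
\[
|\mathcal I|\le CR^2\mathcal B^{1/2}\big(\mathcal A^{1/2}+o(1)\big)+o(1)\,\#X .
\]
Fix a small $\delta>0$, and put $D'=D(0,(1+\delta)R)$ and $l=\lfloor4\delta bR^2\rfloor$. Let $\Omega$ be the set on which
\[
|\#X-bR^2|\le R,\qquad\#(X^c\cap D')\le l,\qquad\mathcal I\le\delta R^2 .
\]
By Lemma \ref{multi}, applied at the radii $R$ and $(1+\delta)R$, the complement of $\Omega$ is negligible.

\underline{Step 2: resampling the disc.} Fix $m$ with $|m-bR^2|\le R$, and let $p_m$ be the density of $\G_m^b$. For any $X'\in(D')^m$, the joint density of the gas satisfies
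\[
P(X',X^c)=c(X^c)\,p_m(X')\,e^{\mathcal I(X',X^c)+o(1)} .
\]
For large $R$, Lemma \ref{confine} gives $\G_m^b((D')^m)\ge1/2$. Conditioned on $(D')^m$, the measure $\G_m^b$ is rotation invariant. Since $h$ is superharmonic, $\mathcal I(\cdot,X^c)$ has nonnegative mean under this conditioned measure. Jensen's inequality then gives
\[
c(X^c)\le3\int_{(D')^m}P(X',X^c)\,dX'.
\]
Consequently,
\[
\PP(\Omega,\ \#X=m,\ X\in E_m^b)\le4e^{\delta R^2}\,\G_m^b(E_m^b)\cdot\binom nm\int_{\#(X^c\cap D')\le l}\int_{(D')^m}P(X',X^c)\,dX'\,dX^c .
\]
The factor after the dot is at most the expected number of ways to choose $m$ particles in $D'$ while leaving at most $l$ others there. It is therefore at most $\binom{m+l}l\le e^{C\sqrt\delta R^2}$. Choose $\delta$ small in terms of $c_0$. For all sufficiently large $R$, depending on $z$, the right side is then at most $e^{-c_0^2R^2/2}$. Sum over $m$, and integrate over $R$ and $z$ using dominated convergence.
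\end{proof}

\begin{proposition}\label{lln}
Let $\phi\ge0$ be continuous and supported in $\mathcal K$, and put $\Phi=\int\phi\rho^{2+\beta/2}d^2z$. There is $r_0=r_0(\beta,Q)>0$ such that the following hold for $0<r\le r_0$.
\begin{enumerate}
\item[(a)] For all $\beta>0$ and $\eta>0$ we have $\PP\big(\kappa_\beta^-\Phi-\eta\le Y_r(\phi)\le\kappa_\beta^+\Phi+\eta\big)\to1$, where $\kappa_\beta^\pm\in(0,\infty)$ depend only on $\beta$.
\item[(b)] If $\beta<\beta_*$, the limit \eqref{kappa} exists in $(0,\infty)$, and $\limsup_n\E|Y_r(\phi)-\kappa_\beta\Phi|\le Cr^\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be given by \eqref{F}. If $|x_i-x_j|\le1$, the set of centres of discs of radius $R$ containing both points has area $\pi R^2+O(R)$. Using \eqref{trunc} and the uniform continuity of $\phi$, we get
\begin{equation}\label{loc}
\limsup_{n\to\infty}\E\bigg|Y_r(\phi)-\int_T^{T^2}\!\!\int\phi(z)\frac{F(X)}{\pi R^2}\,d^2z\,\frac{dR}{R\log T}\bigg|\le C_r\Big(\frac1M+\frac1T\Big).
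\end{equation}
Also $0\le F(X)\le A\,\#X\le A(CR^2+R\mathcal A^{1/2})$, so $F(X)/R^2$ is bounded in $L^2(\mathbb M_{n,T})$. Negligible sets can therefore be ignored in \eqref{loc}. By Lemma \ref{transfer}(a), we can also ignore the set $\{b=0\}$, and replace $F(X)/(\pi R^2)$ by $\rho(z)F(X)/\#X$.

(a) Fix $b=\pi\rho(z)>0$, and let $\E^t$ be the expectation for the probability measure proportional to $e^{tF}\G_m^b$. Dilate by $\sqrt b$. For $|t|\le t_0(b,A)$, the dilated measure has the form \eqref{general}, with $|\nabla_1U-\beta x_1|\le1$ and with $A_0$ depending only on $\beta$. Integration by parts gives $\E^t\sum_ix_i\cdot\nabla_iU=2m+\beta\binom m2$ in the dilated variables, so the hypothesis of Lemma \ref{cond}(c) holds too. Since $\psi_r(\cdot/\sqrt b)=b^{1+\beta/2}\psi_{r\sqrt b}$, \eqref{meanS} and \eqref{trunc} give
\begin{equation}\label{meanF}
\tfrac1m\E^tF=b^{1+\beta/2}\big(\E^t\lambda+O(r^\gamma)\big)+O_r(1/M).
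\end{equation}
Here $\lambda$ refers to the dilated measure, and the errors are uniform in $z$.

By Lemma \ref{cond}, for small $r$ the bracket in \eqref{meanF} lies in an interval $[c_\beta,C_\beta]\subset(0,\infty)$. Since $\frac d{dt}\log\G_m^be^{tF}=\E^tF$, Chernoff's bound shows that
\[
c_\beta b^{1+\beta/2}-C_r/M\le F/m\le C_\beta b^{1+\beta/2}+C_r/M
\]
outside a set of $\G_m^b$-probability exponentially small in $m$, after enlarging $C_r$. Apply Lemma \ref{transfer}(b), and let $n$, $T$ and $M$ tend to infinity, in this order, in \eqref{loc}.

(b) Let $f_m^b=\G_m^bF/m$. By Theorem \ref{conc} and Lemma \ref{transfer}(b), we may replace $F(X)/\#X$ by $f^b_{\#X}$. We next replace the random index $\#X$ by $m_R=\lfloor bR^2-R\rfloor$.

Put $H_j=\int|y|^{\beta j}e^{-\beta|y|^2/2}d^2y$ and $\alpha_j=\log(Z_{j+1}/(Z_jH_j))$. By Jensen's inequality, the mean of $\prod_{i\le j}|y-x_i|^\beta$ over a circle centred at $0$ is at least $|y|^{\beta j}$. Hence the marginal of $\G_{j+1}^b$ on the first $j$ coordinates is at least $e^{-\alpha_j}\G_j^b$. In particular $\alpha_j\ge0$.

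Hadamard's inequality gives $|V|e^{-\sum|x_i|^2/2}\le\prod_{j<m}\sqrt{j!}$. With Lemma \ref{confine}, this yields $Z_m\le2(4\pi m)^m\prod_{j<m}(j!)^{\beta/2}$ for large $m$. By Stirling's formula, $\sum_{j<m}\alpha_j=O(m\log m)$, and so $\sum_{j\ge1}\alpha_jj^{-5/4}<\infty$. For fixed $b>0$, Fubini's theorem and Markov's inequality now show that
\[
\sum_{|j-bR^2|\le R+1}\alpha_j\le R^{3/2}
\]
for all $R\ge1$ outside a set of finite $dR/R$-measure.

Take such an $R$, large, and let $m_R\le m\le bR^2+R$. For fixed $\eta>0$, the event
\[
|F(x_1,\dots,x_{m_R})-m_Rf_{m_R}^b|\le\eta m_R
\]
has $\G_m^b$-probability at least $\frac12e^{-R^{3/2}}$. By Theorem \ref{conc}, it meets the event $|F-mf_m^b|\le\eta m$. Deleting $m-m_R=O(R)$ particles changes $F$ by $O(R)$, so $|f_m^b-f_{m_R}^b|\le3\eta$. This justifies the replacement.

Let $\lambda_m=\G_m^1\lambda=(m-1)Z_m^*/Z_m$, with $\lambda_m=0$ for $m\le1$, and let $\bar\lambda_T(b)=\int_T^{T^2}\lambda_{m_R}\frac{dR}{R\log T}$. Using \eqref{loc} and \eqref{meanF} with $t=0$, and letting $M\to\infty$, we obtain
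\begin{equation}\label{almost}
\limsup_{T\to\infty}\limsup_{n\to\infty}\E\Big|Y_r(\phi)-\int\phi\,\rho\,b^{1+\beta/2}\,\bar\lambda_T(b)\,d^2z\Big|\le Cr^\gamma .
\end{equation}
Apply this first to $Q=|z|^2$, with $\phi=1$ near the closed unit disc. Then $\E Y_r(\phi)=\lambda_n+O(r^\gamma)+o(1)$. Since $r$ is arbitrary, $\lim_T\limsup_n|\lambda_n-\bar\lambda_T(1)|=0$. So $\lambda_n$ converges, and its limit is positive and finite by Lemma \ref{cond}. For general $Q$, the claim now follows from \eqref{almost} by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $f$ be continuous and as in Lemma \ref{cox}. By Lemma \ref{confine}, we may cut off $\bar f$ outside a neighbourhood of $\cS^*$ when computing $Y_r(\bar f)$. Combine Lemma \ref{cox} with Proposition \ref{lln}(b), and let $n\to\infty$ and then $r\to0$. This gives
\[
\E\prod_{y\in\chi^{(n)}}(1-f(y))\longrightarrow\exp\Big(-\kappa_\beta\int\bar f\rho^{2+\beta/2}d^2z\Big).
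\]
Thus the Laplace functionals of $\chi^{(n)}$ converge to those of the stated Poisson process.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $r_n\to0$ so slowly that $r_n^{-2\beta-4}n^{-1/2}\to0$, and that Proposition \ref{lln}(a) holds with $r=r_n$ for all $\eta$ and all $\phi$ in a countable dense family. The measures $Y_{r_n}$ have bounded expected mass by \eqref{meanS}. With probability tending to one, they are supported in any given neighbourhood of $\cS^*$. Every subsequence therefore has a further subsequence along which $Y_{r_n}$ converges in distribution to a random finite measure $\Lambda$ on $\cS^*$. By the choice of $r_n$, almost surely
\[
\kappa_\beta^-\rho^{2+\beta/2}d^2z\le\Lambda\le\kappa_\beta^+\rho^{2+\beta/2}d^2z.
\]
For continuous $f$, Lemma \ref{cox} gives $\E\prod_{y}(1-f(y))\to\E e^{-\Lambda(\bar f)}$. This identifies the limit as the Cox process directed by $|u|^\beta d^2u\,\Lambda(dz)$.
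\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The preceding proofs allow $f$ to be independent of $z$. So the projection of $\chi^{(n)}$ on $\HH_+$ converges along the same subsequences. In the limit, conditionally on $\Lambda$, the numbers
\[
\xi_k=\frac{\pi\Lambda(\C)}{\beta+2}\,t_k^{\beta+2}
\]
are the arrival times of a Poisson process of rate one, and the angles are independent uniform marks. This gives (iii). It also gives (i), where $\pi\Lambda(\C)=\mathcal J$. The variables $(\xi_k/\xi_{k+1})^k$ are independent and uniform on $[0,1]$, whatever the law of $\Lambda$. Hence all subsequences give the same limit in (ii).
\end{proof}

\appendix
\section{Proof of Theorem \ref{conc}}\label{app}

After a dilation, which only changes $A$, we may assume that $\beta b/2=1$. Let $\E^t$ and $\Var^t$ refer to the probability density proportional to $|V|^\beta e^{-\sum|x_i|^2+tF}$. By Chernoff's bound, it suffices to find $t_0,C>0$, independent of $m$, such that
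\begin{equation}\label{var}
\frac{d^2}{dt^2}\log\G_m^be^{tF}=\Var^tF\le Cm,\qquad|t|\le t_0 .
\end{equation}
We use an observation that underlies Berndtsson's complex Pr\'ekopa theorem \cite{Be}. If $H$ is entire on $\C^m$, the mean of $H(e^{i\alpha}x)$ over $\alpha$ is $H(0)$. Since $F$ is rotation invariant, every rotation invariant probability measure satisfies
\begin{equation}\label{rot}
\Var F\le\E|F-H(0)|^2\le\E|F-H|^2 .
\end{equation}
As in \cite{Ch}, we find $H$ by approximating $VF$ by an antisymmetric entire function. Any such function has the form $VH$ with $H$ entire.

\subsection{The case $\beta\le2$}

H\"ormander's theorem \cite[Section 4.4]{H} states the following. If $\varphi-\frac12|x|^2$ is plurisubharmonic on $\C^m$ and $\omega$ is a $\db$-closed $(0,1)$-form in $L^2(e^{-\varphi})$, then $\db v=\omega$ has a solution with $\int|v|^2e^{-\varphi}\le C\int|\omega|^2e^{-\varphi}$, where $C$ is absolute.

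For $|t|A\le1/2$, this applies to $\varphi=\sum|x_i|^2-tF+(2-\beta)\log|V|$ and $\omega=V\db F$. After antisymmetrizing $v$, we have $VF-v=VH$. Hence $\E^t|F-H|^2\le CA^2m$, and \eqref{var} follows from \eqref{rot}.

\subsection{The case $\beta=2+a$ with $a>0$ small}

Now $(2-\beta)\log|V|$ has negative curvature concentrated on the diagonals. We write $|x|^a=w(|x|)e^{as(x)}$ with $w=e^{-ag}$, and we never differentiate the singular factor $w$. Instead, we place it in the coefficients of a $\db$-Laplacian. This is modelled on the Bochner method for Glauber dynamics \cite{BCDP}, and on the use of the positive definiteness of $1-w$ in \cite{KKO}. The curvature of the smooth factor $e^{as}$ will be controlled by antisymmetry.

Assume that $a\le1/4$ and $|t|A\le a$.

\medskip\noindent\underline{Step 1: a matrix inequality.} Let $\mathsf m(r)=(1+r)e^{-r}$. Then $w'=aw\mathsf m/r$, and
\[
-\frac{w''(r)}r=a\,\frac{w(r)}r\Big(\frac{\mathsf m(1-a\mathsf m)}{r^2}+e^{-r}\Big).
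\]
Both $w/r$ and the bracket are positive and decrease to zero. So there is a positive measure $\varpi$ on $(0,\infty)$ with $-w''(r)=3r\int_r^\infty y^{-3}d\varpi(y)$. Integrating twice from infinity gives
\[
1-w(r)=\int\mathsf h(r/y)\,d\varpi(y),\qquad\mathsf h(r)=\big(1-\tfrac32r+\tfrac12r^3\big)\mathbf 1_{r\le1}.
\]
Since $w(0)=0$, $\varpi$ is a probability measure. The function $\mathsf h$ is the normalized volume of the overlap of two balls of diameter one in $\R^3$, so it is positive definite; see \cite{Gn} for mixtures of this type. Since $\mathsf h-r\mathsf h'+r^2\mathsf h''/3=1$ on $(0,1)$, we have
\begin{equation}\label{cdf}
\varpi((0,r])=w-rw'+\tfrac13r^2w''\ge(1-2a)\,w(r).
\end{equation}

For $0<\eta<1$, put $w^\eta(r)=1-\int_{y>\eta}\mathsf h(r/y)\,d\varpi(y)$. This function is Lipschitz and nondecreasing, and equals $w$ on $[\eta,\infty)$. By \eqref{cdf}, its values on $[0,\eta]$ lie between $(1-2a)w(\eta)$ and $w(\eta)$. Set
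\[
w_{ij}=w^\eta(|x_i-x_j|),\qquad w_i=\prod_{j\ne i}w_{ij},\qquad W=\prod_{i<j}w_{ij}.
\]
Let $W_i$, $W_{ij}$ and $W_{ijk}$ denote $W$ with all factors involving the indicated particles removed.

\begin{lemma}\label{matrix}
For all $\xi\in\C^m$,
\[
\Big|\sum_i\xi_i\Big|^2\ge\frac12\sum_iw_i|\xi_i|^2+\sum_{i\ne j}w_{ij}\xi_i\bar\xi_j .
\]
\end{lemma}

\begin{proof}
The matrix with diagonal entries $1$ and off-diagonal entries $1-w_{ij}$ equals
\[
\varpi((0,\eta])\,\mathrm{Id}+\int_{y>\eta}\big(\mathsf h(|x_i-x_j|/y)\big)_{i,j}\,d\varpi(y).
\]
Let $d_i=\min_{j\ne i}|x_i-x_j|$. The integrand is positive semidefinite, and its $i$-th row is the $i$-th row of the identity whenever $y\le d_i$. So the whole matrix dominates the diagonal matrix with entries $\varpi((0,\max(d_i,\eta)])$. By \eqref{cdf}, these are at least $\frac12w^\eta(d_i)\ge\frac12w_i$.
\end{proof}

\noindent\underline{Step 2: a Bochner inequality.} Put
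\[
\varphi=\sum_i|x_i|^2-a\sum_{i<j}s(x_i-x_j)-tF,\qquad B_i=a\sum_{j\ne i}e^{-|x_i-x_j|}.
\]
The complex Hessian of $\varphi$ satisfies
\begin{equation}\label{hess}
\tfrac12-\tfrac14B_i\le\varphi_{i\bar i}\le2-\tfrac14B_i,\qquad|\varphi_{i\bar j}|\le Ca\vartheta_{ij}\quad(i\ne j).
\end{equation}
Integrals without a displayed domain are now over $\C^m$, against $e^{-\varphi}dx$. The formal adjoint of $\db_i$ for this measure is $\delta_i=-\partial_i+\partial_i\varphi$, and $[\db_j,\delta_i]=\varphi_{i\bar j}$. If a weight $\Theta$ does not depend on $x_i$, then for $v\in C_c^\infty$
\begin{equation}\label{one}
\int\Theta|\delta_iv|^2=\int\Theta\big(|\db_iv|^2+\varphi_{i\bar i}|v|^2\big).
\end{equation}

On antisymmetric functions in $L^2(We^{-\varphi})$, consider the operator
\[
\mathcal L=\sum_iw_i^{-1}\delta_i\db_i .
\]
Let $f\in C_c^\infty$ be antisymmetric, let $\omega_i=\db_if$, and put
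\[
E_i=\int W_i|\omega_i|^2,\qquad D_i=\sum_{j\ne i}\int W_{ij}|\db_j\omega_i|^2,\qquad I_i=\sum_{j\ne i}\int\vartheta_{ij}W_{ij}|\omega_i|^2 .
\]
Since $W/w_i=W_i$ does not depend on $x_i$, the operator $\mathcal L$ is symmetric and $\langle\mathcal Lf,f\rangle=\sum_iE_i$. Apply Lemma \ref{matrix} with $\xi_i=w_i^{-1}\delta_i\omega_i$, and use $Ww_{ij}/(w_iw_j)=W_{ij}$. This gives
\[
\|\mathcal Lf\|^2\ge\frac12\sum_i\int W_i|\delta_i\omega_i|^2+\sum_{i\ne j}\int W_{ij}\,\delta_i\omega_i\,\overline{\delta_j\omega_j}.
\]
The weight $W_{ij}$ depends on neither $x_i$ nor $x_j$, and $\db_i\omega_j=\db_j\omega_i$. Two integrations by parts therefore turn the last integral into
\[
\int W_{ij}\big(|\db_j\omega_i|^2+\varphi_{i\bar j}\omega_i\bar\omega_j\big).
\]
Now use \eqref{hess}, \eqref{one}, $W_i\le W_{ij}$ and $B_i\le Ca\sum_{j\ne i}\vartheta_{ij}$. We obtain, with an absolute constant $C$,
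\begin{equation}\label{bochner}
\|\mathcal Lf\|^2\ge\sum_i\big(\tfrac14E_i+D_i-CaI_i\big).
\end{equation}

\noindent\underline{Step 3: exclusion.} The next lemma is a weighted form of the local exclusion principle of Dyson and Lenard \cite{DL}.

\begin{lemma}\label{pauli}
There is an absolute constant $C$ such that $I_i\le C(E_i+D_i)$.
\end{lemma}

\begin{proof}
Fix $i$ and write $\omega=\omega_i$. This function is antisymmetric in the variables $x_j$, $j\ne i$. Apply \eqref{one} in the variable $x_j$ to $\vartheta_{ij}^{1/2}\omega$, with weight $W_{ij}$. By \eqref{hess} and $|\nabla_j\vartheta_{ij}|\le2\vartheta_{ij}$, this gives
\begin{equation}\label{J}
J:=\sum_{j\ne i}\int\vartheta_{ij}W_{ij}\big(|\db_j\omega|^2+|\delta_j\omega|^2+(1+B_j)|\omega|^2\big)\le C_0(D_i+I_i),
\end{equation}
with $C_0$ absolute.

Tile the plane by squares $\square$ of side $\ell\le1$, and put $B(\square)=a\sum_le^{-\dist(x_l,\square)}$. This number does not change when particles move inside $\square$. Let $K\ge1$, and call $\square$ crowded if $B(\square)>K$. We split the $j$-th term of $I_i$ according to the square containing $x_j$.

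\emph{Crowded squares.} If $x_j\in\square$, then $B(\square)\le5(1+B_j)$. So crowded squares contribute at most $5J/K$ to $I_i$.

\emph{Preliminaries on uncrowded squares.} Let one particle $x_j$, or two particles $x_j,x_k$, with $j,k\ne i$, range over an uncrowded square $\square$. Freeze all the others. Put $v(x)=\prod_lw^\eta(|x-x_l|)$, where the product is over the frozen indices $l\ne i$.

Since $|g'(r)|=(1+1/r)e^{-r}$, for $x\in\square$ we have
\[
\sup_\square\log w^\eta(|\cdot-x_l|)-\log w^\eta(|x-x_l|)\le Ca\,e^{-\dist(x_l,\square)}\Big(1+\log\Big(1+\frac{2\ell}{|x-x_l|}\Big)\Big).
\]
The last factor has bounded average over $\square$. Also, the average of $-\log w^\eta(|\cdot-x_l|)$ over $\square$ is at most $C_\ell\,ae^{-\dist(x_l,\square)}$. Summing over $l$ and using Jensen's inequality gives
\begin{equation}\label{v}
\sup_\square v\le C_K\avg_\square v,\qquad\avg_\square v\ge c_{K,\ell}>0 .
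\end{equation}

Next, the function $|x|^2-a\sum_{l\text{ frozen}}s(x-x_l)$ has Laplacian bounded by $4+K$ on $\square$. Subtracting the logarithmic potential of this Laplacian, we write it as $2\re h$ plus a function with gradient $O(K)$, where $h$ is holomorphic in $\square$. The remaining terms of $\varphi$ have bounded gradient in the free variables. Let $u=\omega e^{-h(x_j)}$ if one particle is free, and $u=\omega e^{-h(x_j)-h(x_k)}$ if two are free. After adding a constant to $h$, we have
\begin{equation}\label{gauge}
C_K^{-1}|u|^2\le|\omega|^2e^{-\varphi}\le C_K|u|^2,\qquad|\nabla_ju|^2\le C_K\big(|\db_j\omega|^2+|\delta_j\omega|^2+|\omega|^2\big)e^{-\varphi}.
\end{equation}
Finally, $\vartheta_{ij}$ varies by a bounded factor as $x_j$ ranges over $\square$. Integrals over $\square$ below are against Lebesgue measure.

\emph{Uncrowded squares with one particle other than $x_i$.} The Poincar\'e inequality and \eqref{v} give
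\[
\int_\square|u|^2\le C_K\ell^2\int_\square|\nabla u|^2+C_{K,\ell}\int_\square v|u|^2 .
\]
We have $W_{ij}v(x_j)=W_i$. Moreover, the sum of $\vartheta_{ij}$ over all such particles $x_j$ is $O(\ell^{-2})$, since there is at most one per square. By \eqref{gauge}, these squares contribute at most $C_K\ell^2J+C_{K,\ell}E_i$.

\emph{Uncrowded squares with $N\ge2$ particles other than $x_i$.} In the $j$-th term, insert
\[
1=\frac1{N-1}\sum_{k\ne i,j}\mathbf 1_{x_k\in\square},
\]
and let $x=x_j$ and $y=x_k$ be the free variables. Then $W_{ij}=W_{ijk}v(y)$ and $u(x,y)=-u(y,x)$. Normalize $v$ so that $\sup_\square v=1$, and let $u_0(y)$ be the average of $u(\cdot,y)$ over $\square$. By the Poincar\'e inequality in $x$,
\[
P:=\iint_{\square^2}v(y)|u(x,y)-u_0(y)|^2\le C\ell^2\iint_{\square^2}v(y)|\nabla_xu|^2 .
\]
By antisymmetry, $u_0(x)+u_0(y)=(u_0(y)-u(x,y))+(u_0(x)-u(y,x))$. Therefore
\[
2\int_\square v\int_\square v|u_0|^2\le\iint_{\square^2}v(x)v(y)|u_0(x)+u_0(y)|^2\le4P .
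\]
With \eqref{v}, this gives
\[
\iint_{\square^2}v(y)|u|^2=P+\ell^2\int_\square v|u_0|^2\le C_KP.
\]
By \eqref{gauge}, these squares contribute at most $C_K\ell^2J$.

Altogether, $I_i\le(5/K+C_K\ell^2)J+C_{K,\ell}E_i$. Choose $K$ and then $\ell$ so that the bracket is at most $1/(2C_0)$. The lemma follows from \eqref{J}.
\end{proof}

\noindent\underline{Step 4: conclusion.} By \eqref{bochner} and Lemma \ref{pauli}, there is an absolute $a_*\in(0,1/4]$ such that, for $a<a_*$,
\begin{equation}\label{gap}
\|\mathcal Lf\|^2\ge\tfrac18\langle\mathcal Lf,f\rangle
\end{equation}
for all antisymmetric $f\in C_c^\infty$. We set $\beta_*=2+a_*$.

These functions form a core for the Friedrichs extension of $\mathcal L$. Indeed, for fixed $m$ and $\eta$, the weights $w_i$ and $W$ are Lipschitz and bounded above and below, and $\varphi_{i\bar i}$ is bounded. By \eqref{one}, the form norm controls $\|\delta_if\|$ as well as $\|\db_if\|$, so the form domain lies in $H^1_{\rm loc}$. By interior elliptic regularity, the operator domain lies in $H^2_{\rm loc}$. For a cutoff $\phi$ we have
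\[
[\mathcal L,\phi]f=\sum_iw_i^{-1}\big(\db_i\phi\,\delta_if-\partial_i\phi\,\db_if-\phi_{i\bar i}f\big).
\]
Hence cutting off on large balls and then mollifying approximates $f$ in the graph norm.

By \eqref{gap}, the extension has no spectrum in $(0,\frac18)$. Its kernel consists of antisymmetric entire functions. The function $VF$ lies in the form domain, so there is an entire function $H$ with
\[
\int W|V|^2|F-H|^2\le8\sum_i\int W_i|V|^2|\db_iF|^2 .
\]
Apply \eqref{rot} to the probability measure proportional to $W|V|^2e^{-\varphi}$, and let $\eta\to0$. Since $W,W_i\le1$, dominated convergence gives
\[
\Var^tF\le8\sum_i\E^t\big[e^{a\Gamma_i}|\db_iF|^2\big]\le8A^2m\,\E^te^{a\Gamma_1}.
\]
The last expectation is bounded by Lemma \ref{cond}(a). This proves \eqref{var}, and hence Theorem \ref{conc}.\qed

\begin{remark}[The case $\beta=6$]\label{six}
This remark relies on the Laughlin gap inequality of the recent preprints \cite{OA,Gao}, and is not used elsewhere. In $L^2(e^{-\sum|x_k|^2})$, let $P_{ij}$ be the projection onto the span of $u$ in the variable $u=(x_i-x_j)/\sqrt2$. On antisymmetric entire functions, the kernel of $\sum_{i<j}P_{ij}$ consists of the multiples of $V^3$. The planar inequality in \cite{Gao} states that the rest of the spectrum is bounded away from zero, uniformly in $m$.

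Each $P_{ij}$ commutes with the projection onto entire functions. So the squared distance from $f=V^3F$ to the entire multiples of $V^3$ is at most
\[
\sum_i\|\db_if\|^2+C\sum_{i<j}\|P_{ij}f\|^2.
\]
Since $P_{ij}$ annihilates $V^3\cdot(F|_{u=0})$, Cauchy--Schwarz gives $\|P_{ij}f\|\le CA\|ue^{-|u|^2/4}V^3\|$. Lemma \ref{cond}(a) and \eqref{rot} then give $\Var F\le Cm$ at $\beta=6$ and $t=0$.

For $Q=|z|^2$, it follows from \eqref{meanS} and \eqref{trunc} that $Y_r(1)=\lambda_n+O(r^\gamma)+o(1)$ in probability. By Lemma \ref{cox}, $(\pi\lambda_n)^{1/8}t_k^{(n)}$ converges to the law \eqref{density} with $\beta=6$ and $\mathcal J=1$. This argument does not show that $\lambda_n$ converges, and it does not cover other potentials.
\end{remark}

\end{document}
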